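\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\tg}{\mathrm{tan}}

\begin{document}

\title[The endpoint pressure criterion for Navier-Stokes]{Scale-invariant estimates and the endpoint pressure criterion for the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} We prove that a smooth finite energy solution of the three-dimensional Navier-Stokes equations cannot blow up while its pressure stays bounded in $L^{3/2}(\R^3)$. No smallness is required. This is the missing endpoint of the Serrin-type criteria for the pressure, and it strengthens the $L^3$ criterion of Escauriaza, Seregin and \v{S}ver\'ak. We also prove an interior version for suitable weak solutions, and a one-sided version in which only the negative part of the pressure is bounded, in $L^{3/2,1}(\R^3)$. The main new tool is an estimate of the velocity in $L^\infty_tL^{3,\infty}_x$ by scale-invariant weak Lebesgue norms of the pressure. We combine it with the persistence of singularities along a suitably chosen sequence of scales.

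\section{Introduction}

We study the regularity of solutions to the Navier-Stokes system
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0\qquad\mbox{in }\R^3\times(0,T).
\end{equation}
Here $T<\infty$, and the pressure is given in terms of Riesz transforms by $p=R_iR_j(u_iu_j)$. A \emph{smooth solution on $[0,T)$} is a solution which belongs to $C^1([0,T);H^k(\R^3))$ for every $k$. Each divergence-free Schwartz datum generates such a solution for some $T>0$. The solution extends beyond $T$ unless it is unbounded, in which case we call $T$ a \emph{blow-up time}.

The Ladyzhenskaya-Prodi-Serrin criteria exclude blow-up when $u\in L^l_tL^s_x$ with $\frac2l+\frac3s=1$ and $s>3$. The endpoint $u\in L^\infty_tL^3_x$ is much harder, because this norm does not become small on short time intervals. It was settled by Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}. For the pressure, the corresponding scale-invariant conditions are
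\begin{equation}\label{serrinp}
p\in L^l(0,T;L^s(\R^3)),\qquad \frac2l+\frac3s=2.
\end{equation}
After earlier work including \cite{BdV,CL}, Berselli and Galdi \cite{BG} proved that \eqref{serrinp} excludes blow-up when $s>\frac32$. For $s=\frac32$ the energy method needs a smallness assumption. As far as we know, the following question has remained open.
\begin{itemize}
\item[] \textbf{(Q)}: Can a smooth solution blow up at time $T$ while $\|p(\cdot,t)\|_{L^{3/2}(\R^3)}$ stays bounded?
\end{itemize}
Our main theorem says that it cannot. We write $p_-=\max(-p,0)$, and $L^{s,q}$ for the Lorentz spaces.

\begin{theorem}\label{main}
Let $u$ be a smooth solution on $[0,T)$ and suppose that $T$ is a blow-up time. Then
\begin{equation}\label{twosided}
\limsup_{t\uparrow T}\|p(\cdot,t)\|_{L^{3/2}(\R^3)}=\infty,
\end{equation}
and the same holds with $L^{3/2,q}$ in place of $L^{3/2}$, for every $1\le q<\infty$. Moreover,
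\begin{equation}\label{onesided}
\limsup_{t\uparrow T}\|p_-(\cdot,t)\|_{L^{3/2,1}(\R^3)}=\infty.
\end{equation}
\end{theorem}

\begin{remark}
The criterion \eqref{twosided} can be localised. Theorem \ref{local} in Section \ref{sec.local} shows that a suitable weak solution in a parabolic cylinder is regular in the interior if its pressure lies in $L^\infty_tL^{3/2}_x$.
\end{remark}

\begin{remark}\label{ring}
Since $\|p\|_{L^{3/2}}\le C\|u\|_{L^3}^2$, \eqref{twosided} implies that $\|u(\cdot,t)\|_{L^3}$ is unbounded at a blow-up time. There is no reverse inequality at a fixed time. In cylindrical coordinates $(\varrho,\vartheta,x_3)$, consider the thin circular jet
$$b_\ep=\ep^{-1}g\Big(\frac{\varrho-1}\ep,\frac{x_3}\ep\Big)\vec e_\vartheta,\qquad 0\ne g\in C_0^\infty(\R^2).$$
It is divergence-free and $b_\ep\cdot\nabla b_\ep=-\varrho^{-1}|b_\ep|^2\vec e_\varrho$. Its pressure is therefore bounded by $C/d(x)$, where $d$ is the distance to the unit circle, and by $C|x|^{-3}$ at infinity. So the pressure is bounded in $L^{3/2}$ as $\ep\to0$, whereas $\|b_\ep\|_{L^{3,\infty}}\simeq\ep^{-1/3}$.
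\end{remark}

\subsection{Relation of Theorem \ref{main} to earlier work and strategy of the proof}

The criteria previously available at this level of scaling prevent the pressure from concentrating. Constantin \cite{Con} proved regularity when the integral of $|p|^{3/2}$ over sets of small measure is small, uniformly in time. Suzuki \cite{Suz} and Ji, Wang and Wei \cite{JWW} obtained weak Lebesgue versions of \eqref{serrinp} for small norms. Seregin and \v{S}ver\'ak \cite{SS} proved regularity when $p\ge-g$, where $g\ge0$ is such that the potentials $\int_{B(x_0,R)}g(x,t)|x-x_0|^{-1}dx$ are bounded \emph{and} left-continuous in time. A bound for $p_-$ in $L^{3/2,1}$ gives the first property but not the second. Theorem \ref{main} makes no assumption against concentration.

We follow the scheme which Barker and Prange \cite{BP} devised for vorticity alignment in the half-space. It has two parts.
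\begin{enumerate}
\item The critical hypothesis is converted into bounds for the scaled energies. In \cite{BP} this rests on a pressure estimate intermediate between $p\simeq u\otimes u$ and $\nabla p\simeq u\cdot\nabla u$.
\item These bounds allow one to zoom in on a singular point along \emph{any} sequence of scales, and the singularity persists in the limit (Rusin and \v{S}ver\'ak \cite{RS}). Geometric information on one time slice of the limit then gives a contradiction.
\end{enumerate}
In our setting the first part is Theorem \ref{weakL3}. For the second part, we use an identity from \cite{SS} to choose scales along which the velocity at the final time becomes radial. A radial divergence-free field of locally finite energy vanishes, and this lets us apply the backward uniqueness theorem of \cite{ESS}. The use of weak vanishing of the rescaled final profile as a regularity criterion also appears in Albritton and Barker \cite{AB}.

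\subsection{Scale-invariant estimates for the velocity}

By Remark \ref{ring}, a bound for the velocity in $L^{3,\infty}$ in terms of the $L^{3/2}$ norm of the pressure has to come from the dynamics. The next theorem provides it. We use the convention $L^{\infty,\infty}=L^\infty$.

\begin{theorem}\label{weakL3}
Let $\frac32\le s<\infty$ and $\frac2l+\frac3s=2$. Let $u$ be a smooth solution on $[0,T)$ such that
\begin{equation}\label{weakp}
M:=\|p\|_{L^{l,\infty}(0,T;L^{s,\infty}(\R^3))}<\infty.
\end{equation}
Then $\sup_{t<T}\|u(\cdot,t)\|_{L^{3,\infty}}\le C(s,M,\|u(\cdot,0)\|_{L^{3,\infty}})$. For $s=\frac32$ we have, with a universal constant,
\begin{equation}\label{explicit}
\sup_{t<T}\|u(\cdot,t)\|_{L^{3,\infty}}\le C\big(\|u(\cdot,0)\|_{L^{3,\infty}}+1+M^2\big).
\end{equation}
\end{theorem}

The closest earlier result is due to Barker and Wang \cite{BW}. Under \eqref{weakp} with $1<l<\infty$, they showed that the Hausdorff dimension of the singular set at time $T$ is arbitrarily small. Theorem \ref{weakL3} implies that this set is finite, see Section \ref{sec.further}.

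The proof uses energies which only see velocities above a given level, in the spirit of the truncation methods of Beir\~ao da Veiga \cite{BdV} and Vasseur \cite{Vas}. If one estimates the work of the pressure by interpolating between \eqref{weakp} and $p\simeq u\otimes u$, then for $s=\frac32$ one gets the dissipation multiplied by a power of $M$. This cannot be absorbed. We cut the pressure at a suitable height instead. The part below that height is estimated by \eqref{weakp}. The part above it is estimated by $\nabla p\simeq u\cdot\nabla u$, and it is supported on a set of small measure. The size of this set supplies the small factor that the norm of $p$ does not.

\subsection{Morrey bounds and negative pressure near a singularity}

For $b\in L^2_{loc}(\R^3)$, let
$$\|b\|_{\MM}^2:=\sup_{x\in\R^3,\,r>0}\frac1r\int_{B(x,r)}|b|^2dy.$$
We have $\|b\|_\MM\le C\|b\|_{L^{3,\infty}}$. The second part of the scheme gives the following lower bound, from which Theorem \ref{main} will be deduced.

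\begin{theorem}\label{logthm}
Let $u$ be a smooth solution on $[0,T)$ such that
\begin{equation}\label{hyp3}
\sup_{0\le t<T}\big(\|u(\cdot,t)\|_{\MM}+\|p_-(\cdot,t)\|_{L^{3/2,\infty}}\big)<\infty.
\end{equation}
If $(x_0,T)$ is a singular point of $u$, then
\begin{equation}\label{loglower}
\liminf_{t\uparrow T}\frac1{|\log(T-t)|}\int_{B(x_0,1)}\frac{p_-(x,t)}{|x-x_0|+\sqrt{T-t}}\,dx>0.
\end{equation}
\end{theorem}

\subsection{Outline}

Section \ref{sec.pressure} contains two estimates for the pressure at a fixed time. Theorem \ref{weakL3} and the bounds on the scaled energies are proved in Section \ref{sec.scale}. Theorems \ref{logthm} and \ref{main} are proved in Section \ref{sec.blow}. Section \ref{sec.further} lists some consequences and limitations, and Section \ref{sec.local} treats the local setting.

\subsection{Notations, definitions and quoted results}\label{sec.not}

For $z=(x,t)$ we set $Q(z,r)=B(x,r)\times(t-r^2,t)$. We omit the centre when it is the origin, and $Q(\infty)=\R^3\times(-\infty,0)$. We often write $u(t)$ for $u(\cdot,t)$. The decreasing rearrangement of $|f|$ is $f^*$, and $\|f\|_{L^{s,\infty}}=\sup_\tau\tau^{1/s}f^*(\tau)$. The tangential part of a vector field $b$ is $b_\tg(y)=b(y)-|y|^{-2}(b(y)\cdot y)y$.

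For $\psi\in C_0^\infty(\R^3)$ we have $|R_iR_j\psi(y)|\le C_\psi(1+|y|)^{-3}$. If $\int|b|^2(1+|y|)^{-3}dy<\infty$, we can therefore define the pressure of $b$ as the distribution
$$\langle\PP[b],\psi\rangle:=\int b_ib_j\,R_iR_j\psi\,dy.$$
It satisfies
\begin{equation}\label{Pid}
\langle\PP[b],\Delta\psi\rangle=-\int b\otimes b:\nabla^2\psi\,dy,\qquad \|\PP[b]\|_{L^{3/2,\infty}}\le C\|b\|_{L^{3,\infty}}^2.
\end{equation}
Summing over dyadic shells gives
\begin{equation}\label{tail}
\int_{|y|>\rho}|b|^2|y|^{-3}dy\le C\rho^{-2}\|b\|_\MM^2.
\end{equation}
Hence $\PP[b_k]\to\PP[b]$ in distributions if $b_k\to b$ strongly in $L^2_{loc}$ and $\sup_k\|b_k\|_\MM<\infty$.

A pair $(u,p)$ is a \emph{suitable weak solution} in a bounded cylinder if $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^{3/2}$ there, the equations hold in distributions, and
\begin{equation}\label{lei}
\int\varphi|u|^2(t)\,dx+2\int^t\!\!\int\varphi|\nabla u|^2\le\int^t\!\!\int|u|^2(\partial_t\varphi+\Delta\varphi)+(|u|^2+2p)u\cdot\nabla\varphi
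\end{equation}
for almost every $t$ and all smooth $\varphi\ge0$ vanishing near the parabolic boundary. We always take the representative of $u$ which is weakly continuous in $L^2$ up to the final time. A point $z$, possibly at the final time, is \emph{regular} if $u$ is bounded in some $Q(z,r)$, and \emph{singular} otherwise. The scaled quantities are
\begin{align*}
A(z,r)&=\sup_{t-r^2<t'\le t}\frac1r\int_{B(x,r)}|u(t')|^2, & E(z,r)&=\frac1r\int_{Q(z,r)}|\nabla u|^2,\\
C(z,r)&=\frac1{r^2}\int_{Q(z,r)}|u|^3, & D(z,r)&=\frac1{r^2}\int_{Q(z,r)}|p|^{3/2}.
\end{align*}
For $0<\rho\le\infty$, let $\KK(K,\rho)$ be the set of pairs which, in every cylinder $Q(z,r)\subset Q(\rho)$, are suitable weak solutions with $(A+E+D)(z,r)\le K$.

We use the following known results. The first three concern suitable weak solutions.
\begin{itemize}
\item[(R1)] \cite[Lemma 2.2]{ESS}. There is $\ep_0>0$ such that $(C+D)(z,r)<\ep_0$ implies $|\nabla^ju|\le c_jr^{-1-j}$ in $\overline{Q(z,r/2)}$ for all $j\ge0$.
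\item[(R2)] See for instance \cite{SerM}. For $0<\theta<1$ we have $D(z,\theta r)\le c\,(\theta D(z,r)+\theta^{-2}C(z,r))$.
\item[(R3)] \cite{CKN}, and \cite{LS} for backward cylinders. The singular set has zero one-dimensional parabolic Hausdorff measure.
\end{itemize}
In the next two, $\omega$ is a vector field such that $\omega,\nabla\omega,\nabla^2\omega,\partial_t\omega$ are bounded and $|\partial_t\omega-\Delta\omega|\le c(|\omega|+|\nabla\omega|)$ in the region considered.
\begin{itemize}
\item[(R4)] \cite[Theorem 5.1]{ESS}. If the region is $H\times(-1,0]$, with $H$ a half-space, and $\omega(\cdot,0)=0$, then $\omega\equiv0$.
\item[(R5)] \cite[Theorem 4.1]{ESS}. If the region is $B(x,r)\times(t_1,t]$ and $\omega=0$ in some $Q((x,t),r')$, then $\omega(\cdot,t)=0$ in $B(x,r)$.
\end{itemize}

We record two standard consequences. At a regular point $C(z,r)\to0$ as $r\to0$, and then $D(z,r)\to0$ by iterating (R2). The hypothesis of (R1) is stable under small changes of $z$. So the singular set is relatively closed, and all spatial derivatives of $u$ are locally bounded off it. Next, a smooth solution on $[0,T)$ satisfies the energy equality, so $|u|^3+|p|^{3/2}$ is integrable on $\R^3\times(0,T)$. By (R1) it is bounded for large $|x|$. Hence, if $T$ is a blow-up time, there is a singular point $(x_0,T)$.

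\section{Estimates for the pressure at a fixed time}\label{sec.pressure}

The following proposition is the intermediate estimate described in the Introduction.

\begin{proposition}\label{inter}
Let $b\in\bigcap_kH^k(\R^3)$ be divergence-free and let $p=\PP[b]$. Set
$$a:=\frac{|b|^2}{1+|b|^2},\qquad \DD:=\int a|\nabla b|^2dx.$$
For $\delta>0$, let $\mu=p^*(\delta^3)$ and $p^\flat=\max(-\mu,\min(p,\mu))$. Then, with a universal constant $C$,
\begin{equation}\label{interest}
\Big|\int ab\cdot\nabla p\,dx\Big|\le2\Big(\int a|p^\flat|^2dx\Big)^{\frac12}\DD^{\frac12}+C\delta^{\frac32}\DD^{\frac12}+C\delta\DD.
\end{equation}
\end{proposition}

\begin{proof}
A direct computation gives $|b||\nabla a|\le2a|\nabla b|$. Thus $|\nabla(ab)|\le3a|\nabla b|$, and since $a\le1$, Sobolev's inequality yields
\begin{equation}\label{sob}
\|ab\|_{L^6}\le C\DD^{\frac12}.
\end{equation}
The set $S=\{|p|>\mu\}$ has measure at most $\delta^3$. Both $p^\flat$ and $p^\sharp:=p-p^\flat$ belong to $H^1$, and $\nabla p^\sharp=\mathbf 1_S\nabla p$.

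\noindent\textbf{Step 1: the pressure below the height $\mu$}\\
We integrate by parts and use $\nabla\cdot b=0$:
$$\Big|\int ab\cdot\nabla p^\flat\Big|=\Big|\int p^\flat\,b\cdot\nabla a\Big|\le2\int a|p^\flat||\nabla b|.$$
The Cauchy-Schwarz inequality gives the first term of \eqref{interest}.

\noindent\textbf{Step 2: the pressure above the height $\mu$}\\
We have $\int b\cdot\nabla p^\sharp=0$ and $|(a-1)b|=|b|/(1+|b|^2)\le\frac12$. Therefore
$$\Big|\int ab\cdot\nabla p^\sharp\Big|=\Big|\int(a-1)b\cdot\nabla p^\sharp\Big|\le\frac12\int_S|\nabla p|.$$
Write $\nabla p=-\nabla\Delta^{-1}\nabla\cdot(f_1+f_2)$, with $f_1=\mathbf 1_{\{|b|\le1\}}b\cdot\nabla b$ and $f_2=\mathbf 1_{\{|b|>1\}}b\cdot\nabla b$. Where $|b|\le1$ we have $|b|^2\le2a$, so $\|f_1\|_{L^2}^2\le2\DD$. Where $|b|>1$ we have $a\ge\frac12$, so by \eqref{sob}
$$\|f_2\|_{L^{3/2}}\le2\|ab\|_{L^6}(2\DD)^{\frac12}\le C\DD.$$
The operator $\nabla\Delta^{-1}\nabla\cdot$ is bounded on $L^2$ and on $L^{3/2}$. By H\"older's inequality,
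$$\int_S|\nabla p|\le C|S|^{\frac12}\|f_1\|_{L^2}+C|S|^{\frac13}\|f_2\|_{L^{3/2}}\le C\delta^{\frac32}\DD^{\frac12}+C\delta\DD.\qedhere$$
\end{proof}

The next lemma is a smoothed form of the identity of Seregin and \v{S}ver\'ak \cite{SS}. We need it for rough fields, whose pressure is only a distribution.

\begin{lemma}\label{virial}
Suppose that $\int|b|^2(1+|y|)^{-3}dy<\infty$ and that $\PP[b]\ge-h$, where $0\le h\in L^1_{loc}(\R^3)$. Then for $0<r\le R$,
\begin{equation}\label{vir}
\int_{B(R)}\Big(\frac{|b_\tg|^2}{r+|y|}+\frac{r^2|b|^2}{(r+|y|)^3}\Big)dy\le C\int_{B(4R)}\frac{h\,dy}{r+|y|}+C\int_{\R^3}\frac{R^2|b|^2\,dy}{(R+|y|)^3}.
\end{equation}
The last integral is at most $C\|b\|_\MM^2$.
\end{lemma}

\begin{proof}
The last statement follows from \eqref{tail}. Denote the right hand side of \eqref{vir}, without the constants, by $J$. Take $\chi\in C_0^\infty(B(2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(1)$, and let $\chi_R=\chi(\cdot/R)$. The distribution $\nu=\PP[b]+h$ is a nonnegative measure. We test it with $\chi_{2R}$ and use $|R_iR_j\chi_{2R}|\le CR^3(R+|y|)^{-3}$. This gives $\nu(B(2R))\le CRJ$.

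Let $\phi=(r^2+|y|^2)^{1/2}$. Then $0\le\Delta\phi\le3/\phi$ and
$$b\otimes b:\nabla^2\phi=\frac{|b_\tg|^2}\phi+\frac{r^2|b-b_\tg|^2}{\phi^3}\ge\max\Big(\frac{|b_\tg|^2}\phi,\frac{r^2|b|^2}{\phi^3}\Big).$$
By \eqref{Pid}, the function $\psi=\chi_R\phi$ satisfies
$$\int b\otimes b:\nabla^2\psi\,dy+\int\Delta\psi\,d\nu=\int h\Delta\psi\,dy.$$
We have $\psi=\phi$ in $B(R)$, and $|\nabla^2\psi|\le C/R$ outside $B(R)$. Dropping the nonnegative term $\int_{B(R)}\Delta\phi\,d\nu$, we obtain
$$\int_{B(R)}b\otimes b:\nabla^2\phi\le3\int_{B(R)}\frac h\phi+\frac CR\Big(\nu(B(2R))+\int_{B(2R)}(|b|^2+h)\Big)\le CJ.\qedhere$$
\end{proof}

Let $u$ be a smooth solution. We apply the lemma to $b=u(x+\cdot,t)$ and let $R\to\infty$. The last term of \eqref{vir} tends to zero because $b\in L^2$. We recover the bound of \cite{SS},
\begin{equation}\label{morreyone}
\|u(t)\|_\MM^2\le C\sup_{x}\int\frac{p_-(y,t)}{|x-y|}dy\le C\|p_-(t)\|_{L^{3/2,1}}.
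\end{equation}

\section{Control of scale-critical quantities}\label{sec.scale}

\subsection{The weak $L^3$ bound}

\begin{proof}[Proof of Theorem \ref{weakL3}]
Constants in this proof depend only on $s$.

\noindent\textbf{Step 1: a family of energies}\\
For $\xi\in\R^3$, let $a(\xi)=|\xi|^2/(1+|\xi|^2)$ and
$$F(\xi):=\int_0^{|\xi|}\frac{\sigma^3\,d\sigma}{1+\sigma^2}.$$
Then $\nabla F(\xi)=a(\xi)\xi$ and $\nabla^2F(\xi)\ge a(\xi)I$. Moreover,
\begin{equation}\label{Fbounds}
\tfrac14a(\xi)|\xi|^2\le F(\xi)\le\min\big(\tfrac14|\xi|^4,\tfrac12|\xi|^2\big).
\end{equation}
For $\lambda>0$, define
$$e(\lambda,t):=\lambda^3\int F\big(u(x,t)/\lambda\big)dx.$$
We have $F(\xi)\ge\frac18$ for $|\xi|\ge1$. This and the layer cake formula give
\begin{equation}\label{equiv}
\tfrac18\|u(t)\|_{L^{3,\infty}}^3\le\sup_{\lambda>0}e(\lambda,t)\le\tfrac\pi2\|u(t)\|_{L^{3,\infty}}^3.
\end{equation}
Fix $T'<T$ and set
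$$Y_0:=\sup_{\lambda>0}e(\lambda,0),\qquad Y:=2+\sup_{\lambda>0,\ 0\le t\le T'}e(\lambda,t)<\infty.$$
We have to bound $Y$ independently of $T'$.

Fix $\lambda>0$, and replace $u$ by the solution $\lambda^{-1}u(x/\lambda,t/\lambda^2)$ and $T'$ by $\lambda^2T'$. This leaves $M$, $Y_0$ and $Y$ unchanged, and it turns the level $\lambda$ into the level $1$. So it is enough to estimate $e(t):=e(1,t)$ in terms of $M$, $Y_0$ and $Y$.

\noindent\textbf{Step 2: the differential inequality}\\
We multiply \eqref{NS} by $\nabla F(u)=au$, where $a=a(u)$, and integrate. The transport term vanishes. With $\DD(t)=\int a|\nabla u|^2$, we get
$$e'+\DD\le\Big|\int au\cdot\nabla p\Big|.$$
We apply Proposition \ref{inter} with a universal $\delta$, so small that the last term of \eqref{interest} is at most $\DD/4$. Young's inequality gives
\begin{equation}\label{diff}
e'+\tfrac12\DD\le C+CI,\qquad I(t):=\int a|p^\flat|^2dx.
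\end{equation}

\noindent\textbf{Step 3: a lower bound for the dissipation}\\
Let $\theta=\frac18$. Where $|u|\le\theta$, \eqref{Fbounds} gives $F(u)\le2\theta^4F(u/\theta)$. This region contributes at most $2\theta e(\theta,t)\le Y/4$ to $e(t)$. The set $\{|u|>\theta\}$ has measure at most $CY$ by \eqref{equiv}, and $F(u)\le C|au|^2$ on it. By H\"older's inequality and \eqref{sob},
$$e\le\tfrac14Y+CY^{\frac23}\DD.$$
Together with \eqref{diff}, this gives $(e-\frac Y4)'+\gamma(e-\frac Y4)\le C+CI$ with $\gamma=cY^{-2/3}$. Therefore
\begin{equation}\label{gron}
e(t)\le Y_0+\tfrac14Y+CY^{\frac23}+C\int_0^t\exp(-\gamma(t-t'))I(t')dt'.
\end{equation}

\noindent\textbf{Step 4: conclusion for $s=\frac32$}\\
The rearrangement of $p^\flat$ is $p^*(\max(\tau,\delta^3))\le M\max(\tau,\delta^3)^{-2/3}$. Hence $I\le\|p^\flat\|_{L^2}^2\le CM^2$. We insert this in \eqref{gron} and take the supremum over $\lambda$ and $t$:
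$$Y\le2+Y_0+\tfrac14Y+C(1+M^2)Y^{\frac23}.$$
It follows that $Y^{1/3}\le C(Y_0^{1/3}+1+M^2)$. By \eqref{equiv}, this proves \eqref{explicit}.

\noindent\textbf{Step 5: conclusion for $s>\frac32$}\\
Now $1<l<\infty$. Let $m(t)=\|p(t)\|_{L^{s,\infty}}$. By \eqref{Pid} and \eqref{equiv}, the spatial rearrangements satisfy
$$p^*(\tau)\le\min\big(m\tau^{-\frac1s},C(Y/\tau)^{\frac23}\big),\qquad a^*(\tau)\le C\min\big(1,(Y/\tau)^{\frac23}\big).$$
Take $\alpha=2$ if $l>2$, and $\alpha=\frac{1+l}2$ if $l\le2$. In both cases $1<\alpha\le2$ and $\alpha<l$. Set
$$\kappa:=\frac\alpha s+\frac23(2-\alpha)=\frac43-\frac{2\alpha}{3l}\in\Big(\frac23,\frac43\Big).$$
We use the first bound for $p^*$ with the power $\alpha$ and the second with the power $2-\alpha$. The Hardy-Littlewood rearrangement inequality gives
$$I\le Cm^\alpha Y^{\frac23(2-\alpha)}\int_0^\infty\frac{\min(1,(Y/\tau)^{\frac23})}{(1+\tau)^{\kappa}}d\tau\le Cm^\alpha Y^{\frac23(2-\alpha)+(1-\kappa)_+}\log Y.$$
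The same inequality in the time variable gives
$$\int_0^t\exp(-\gamma(t-t'))m(t')^\alpha dt'\le M^\alpha\int_0^\infty\exp(-\gamma\tau)\tau^{-\frac\alpha l}d\tau=CM^\alpha Y^{\kappa-\frac23}.$$
Thus \eqref{gron} leads to
$$Y\le2+Y_0+\tfrac14Y+CY^{\frac23}+CM^\alpha Y^\beta\log Y,\qquad\beta:=\max(1,\kappa)-\tfrac23(\alpha-1).$$
If $l>2$, then $\beta\le\frac23$. If $l\le2$, then $\alpha/l>\frac12$, so $\kappa<1$ and again $\beta<1$. Hence $Y\le C(s,M,Y_0)$.
\end{proof}

\subsection{Scaled energy and pressure under a Morrey bound}

The next lemma is a whole-space form of a known estimate, see \cite{SerM}. We include the short proof.

\begin{lemma}\label{scaled}
Let $u$ be a smooth solution on $[0,T)$ with $\sup_t\|u(t)\|_\MM^2\le K_0$. Then $(A+E+D)(z,r)\le K(K_0)$ for every $Q(z,r)\subset\R^3\times(0,T)$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Let $J\subset[0,T)$ be a compact interval of length at most $1$, and let $\mathcal E=\sup_x\int_J\int_{B(x,1)}|\nabla u|^2<\infty$. By interpolation and Sobolev's inequality,
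$$\int_J\int_{B(x,4)}|u|^3\le CK_0^{\frac34}(K_0+\mathcal E)^{\frac34}.$$
By \eqref{tail}, $p$ differs from $R_iR_j(\mathbf 1_{B(x,4)}u_iu_j)$ by at most $CK_0$ in $B(x,2)$. The Calder\'on-Zygmund inequality then shows that $\int_J\int_{B(x,2)}|p|^{3/2}$ obeys the same bound. We write the local energy equality on $J$ with a time-independent cut-off, supported in $B(x,2)$ and equal to $1$ on $B(x,1)$. Taking the supremum over $x$, we get
$$\mathcal E\le CK_0+CK_0^{\frac34}(K_0+\mathcal E)^{\frac34}.$$
Hence $\mathcal E\le C(K_0)$, and the lemma follows.
\end{proof}

\begin{remark}[external forces]\label{force}
In Section \ref{sec.local} we need the following variant. Let $u$ be divergence-free, bounded in $L^2$, and locally Lipschitz from $[0,T)$ into every $H^k$. Suppose that it solves \eqref{NS} with a right hand side $g\in L^\infty(0,T;L^{6/5}\cap L^2)$, and that $p=\PP[u]\in L^\infty_tL^{3/2,\infty}_x$. Then $u\in L^\infty_tL^{3,\infty}_x$, and $A+E+D$ is uniformly bounded on the cylinders of radius $r\le1$.

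Indeed, for $\lambda\le1$ we have $e(\lambda,t)\le\frac12\|u(t)\|_{L^2}^2$ by \eqref{Fbounds}. For $\lambda\ge1$, the rescaled force has $L^{6/5}$ norm $\lambda^{-1/2}\|g\|_{L^{6/5}}$. By \eqref{sob}, it adds at most $\frac14\DD+C\|g\|_{L^{6/5}}^2$ to the right hand side of \eqref{diff}. Steps 3 and 4 then apply with different constants. In the proof of Lemma \ref{scaled}, the force adds at most $Cr^{3/2}K_0^{1/2}\|g\|_{L^\infty_tL^2_x}$ to the bound for $\mathcal E$.
\end{remark}

\section{Regularity criteria in terms of the pressure}\label{sec.blow}

We deduce Theorem \ref{logthm} from the following proposition on ancient solutions.

\begin{proposition}\label{ancient}
Let $(v,\pi)\in\KK(K,\infty)$. Suppose that $v(0)_\tg=0$, and that for every $t<0$ there is $0\le h_t\in L^{3/2,\infty}(\R^3)$ with $\PP[v(t)]\ge-h_t$. Then $v=0$ in $\R^3\times(-1,0)$.
\end{proposition}

\subsection{Compactness and persistence of singularities}

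By (R1) and (R2), there are $\theta,\ep_1\in(0,1)$ depending only on $K$ with the following property. If $(u,p)\in\KK(K,\rho)$ and $Q(z,r)\subset Q(\rho)$, then
\begin{equation}\label{eps}
C(z,r)<\ep_1\quad\Longrightarrow\quad|\nabla^ju|\le c_j(\theta r)^{-1-j}\ \mbox{ in }\overline{Q(z,\theta r/2)},\quad j\ge0.
\end{equation}
To see this, note that $(C+D)(z,\theta r)\le c\theta K+(c+1)\theta^{-2}\ep_1$, and choose first $\theta$ and then $\ep_1$.

In the next lemma, part (ii) is the persistence of singularities from \cite{RS}. Part (iii) adapts the covering argument used in \cite{SS} to prove strong continuity in time.

\begin{lemma}\label{compact}
Let $(u^{(k)},p^{(k)})\in\KK(K,\rho_k)$ with $\rho_k\to\infty$, where $\rho_k=\infty$ is allowed. There are a subsequence and $(v,\pi)\in\KK(K,\infty)$ such that:
\begin{enumerate}
\item[(i)] $u^{(k)}\to v$ in $L^3(Q(R))$ for every $R$, and $u^{(k)}(s_k)\rightharpoonup v(t)$ in $L^2_{loc}$ whenever $0\ge s_k\to t$;
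\item[(ii)] if $(0,0)$ is singular for every $u^{(k)}$, then it is singular for $v$;
\item[(iii)] $u^{(k)}(t)\to v(t)$ strongly in $L^2_{loc}$ for every $t\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each $Q(R)$ the sequence $u^{(k)}$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, hence in $L^{10/3}$, and $p^{(k)}$ is bounded in $L^{3/2}$. By the equation, $\partial_tu^{(k)}$ is bounded in $L^{3/2}_tW^{-1,3/2}_x$. The Aubin-Lions and Arzel\`a-Ascoli theorems give (i) along a diagonal subsequence, with $p^{(k)}\rightharpoonup\pi$ in $L^{3/2}(Q(R))$. The equations, the inequality \eqref{lei} and the bound on $A+E+D$ pass to the limit.

Let $z$ be a regular point of $v$. For some $r>0$ we have $C(z,r)<\ep_1$ for $v$, and therefore also for $u^{(k)}$ with $k$ large. By \eqref{eps}, $u^{(k)}$ and $\nabla u^{(k)}$ are then uniformly bounded in $\overline{Q(z,\theta r/2)}$. This proves (ii).

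Fix $t\le0$ and let $\Sigma_t$ be the closed set of $x$ such that $(x,t)$ is singular for $v$. By the previous paragraph and (i), $u^{(k)}(t)\to v(t)$ locally uniformly off $\Sigma_t$. Let $R,\eta>0$. By (R3), we can cover $\Sigma_t\cap\overline{B(R)}$ by finitely many open balls whose radii have sum less than $\eta$. By the bound on $A$, the integrals of $|u^{(k)}(t)|^2$ and $|v(t)|^2$ over their union are at most $K\eta$. Hence
$$\limsup_{k\to\infty}\int_{B(R)}|u^{(k)}(t)-v(t)|^2dx\le4K\eta,$$
and (iii) follows.
\end{proof}

\subsection{Rigidity on one time slice}

\begin{lemma}\label{radial}
If $\|b\|_\MM<\infty$, $\nabla\cdot b=0$ and $b_\tg=0$, then $b=0$.
\end{lemma}

\begin{proof}
Write $b=\beta\,y/|y|$. For $g\in C^\infty(\mathbb S^2)$, let $G(r)=r^2\int_{\mathbb S^2}\beta(r\sigma)g(\sigma)d\sigma$. Testing $\nabla\cdot b=0$ with $\zeta(|y|)g(y/|y|)$, where $\zeta\in C_0^\infty(0,\infty)$, shows that $G$ is constant. Since $\int_0^\rho|G|\,dr\le C\int_{B(\rho)}|b|\le C\rho^2$ for all $\rho>0$, the constant is zero. As $g$ is arbitrary, $\beta=0$.
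\end{proof}

\begin{lemma}\label{rigid}
Let $(w,\pi)\in\KK(K,\infty)$ and $t_0\le0$. If $\PP[w(t_0)]\ge0$, then $w(t_0)=0$.
\end{lemma}

The straight jet $g(y_1,y_2)\vec e_3$ with $g\in C_0^\infty(\R^2)$ has finite Morrey norm and zero pressure. So it matters here that $w(t_0)$ is a slice of an ancient solution. This enters through Lemma \ref{compact}(iii).

\begin{proof}
Let $b=w(t_0)$, so that $\|b\|_\MM^2\le K$. We apply Lemma \ref{virial} with $h=0$ and $r=1$, and let $R\to\infty$. This gives
\begin{equation}\label{tanfinite}
\int_{\R^3}\frac{|b_\tg|^2}{1+|y|}dy<\infty.
\end{equation}
The solutions $Rw(Ry,t_0+R^2s)$, with their pressures, belong to $\KK(K,\infty)$. By Lemma \ref{compact}(iii), there is a sequence $R_k\to\infty$ such that $b_k:=R_kb(R_k\cdot)$ converges strongly in $L^2_{loc}$ to some $b_\infty$. For every $N>1$, \eqref{tanfinite} gives
$$\int_{1/N<|y|<N}\frac{|(b_k)_\tg|^2}{|y|}dy=\int_{R_k/N<|y|<NR_k}\frac{|b_\tg|^2}{|y|}dy\to0.$$
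So $(b_\infty)_\tg=0$, and $b_\infty=0$ by Lemma \ref{radial}. We now use Lemma \ref{virial} again, with $R=R_k$:
$$\int_{B(R_k)}\frac{|b|^2}{(1+|y|)^3}dy\le C\int_{\R^3}\frac{|b_k|^2}{(1+|y|)^3}dy.$$
The right hand side tends to zero, by the strong convergence and \eqref{tail}. Hence $b=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ancient}]
By Lemma \ref{radial}, $v(0)=0$.

\noindent\textbf{Step 1: regularity near spatial infinity}\\
Let $|x_k|\to\infty$. By Lemma \ref{compact}, a subsequence of $v(x_k+\cdot,\cdot)$ converges to some $w$ which, with its pressure, lies in $\KK(K,\infty)$. Fix $t<0$. For every $\eta>0$ the function $h_t\mathbf 1_{\{h_t>\eta\}}$ is integrable, so $h_t(x_k+\cdot)\to0$ in $L^1_{loc}$. By Lemma \ref{compact}(iii) and the continuity of $\PP$, we get $\PP[w(t)]\ge0$. Lemma \ref{rigid} shows that $w(t)=0$. Thus $w\equiv0$.

Since the sequence $x_k$ was arbitrary, $\int_{Q((x,0),2/\theta)}|v|^3\to0$ as $|x|\to\infty$. By \eqref{eps}, there is $R_0$ such that $v$ and each of its spatial derivatives are bounded in $\{|x|>R_0\}\times(-1,0]$.

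\noindent\textbf{Step 2: backward uniqueness}\\
The vorticity $\omega=\nabla\times v$ solves $\partial_t\omega-\Delta\omega=\omega\cdot\nabla v-v\cdot\nabla\omega$. Let $H=\{x_3>R_0\}$. By Step 1 and the fact that $v(0)=0$, (R4) applies. Hence $\omega=0$ in $H\times(-1,0]$.

\noindent\textbf{Step 3: unique continuation}\\
Let $(x,t)$ be a regular point of $v$ with $-1<t<0$. By (R3), the set $\Sigma_t$ of singular points at time $t$ has zero length. So almost every ray from $x$ avoids it, and there is a segment from a point of $H$ to $x$ which does not meet $\Sigma_t$. By compactness, there are $\rho>0$ and $t_1\in(-1,t)$ such that $v$ and its spatial derivatives are bounded within distance $\rho$ of the segment, for times in $(t_1,t]$.

Decreasing $\rho$ if necessary, choose balls $B_0,\ldots,B_n$ of radius $\rho$ centred on the segment, such that $B_0\subset H$, $x\in B_n$, and the centre of $B_{i+1}$ lies in $B_i$. Suppose that $\omega=0$ in $B_i\times(t_1,t]$. Applying (R5) with each final time in $(t_1,t]$, we get $\omega=0$ in $B_{i+1}\times(t_1,t]$. By induction, $\omega(x,t)=0$.

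Thus $\omega=0$ almost everywhere in $\R^3\times(-1,0)$. For almost every $t\in(-1,0)$, the field $v(t)$ is therefore harmonic. It has finite Morrey norm, so it vanishes.
\end{proof}

\subsection{Proofs of Theorems \ref{logthm} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{logthm}]
We take $x_0=0$. Suppose that $(0,T)$ is singular and that the quotient in \eqref{loglower} tends to zero along a sequence $t_k\uparrow T$.

\noindent\textbf{Step 1: choice of the scales}\\
Let $r_k=\sqrt{T-t_k}$ and $L_k=\log(1/(4r_k))\to\infty$. We apply Lemma \ref{virial} with $b=u(t_k)$, $h=p_-(t_k)$, $r=r_k$ and $R=\frac14$. By \eqref{hyp3} and the choice of $t_k$,
$$\int_{r_k<|y|<1/4}\frac{|u(t_k)_\tg|^2}{|y|}dy\le\eta_kL_k\qquad\mbox{with}\quad\eta_k\to0.$$
Choose $N_k\to\infty$ such that $N_k\le L_k/2$ and $N_k\eta_k\to0$. The interval $(r_k,\frac14)$ contains at least $L_k/(4N_k)$ disjoint intervals of the form $(Re^{-N_k},Re^{N_k})$. For one of them, with $R=R_k$, we have
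\begin{equation}\label{goodscale}
\int_{R_ke^{-N_k}<|y|<R_ke^{N_k}}\frac{|u(t_k)_\tg|^2}{|y|}dy\le4N_k\eta_k\to0.
\end{equation}
Both $R_k$ and $r_k/R_k$ are at most $e^{-N_k}$, so they tend to zero.

\noindent\textbf{Step 2: rescaling and passage to the limit}\\
Define
$$u^{(k)}(y,s)=R_ku(R_ky,T+R_k^2s),\qquad p^{(k)}(y,s)=R_k^2p(R_ky,T+R_k^2s).$$
By Lemma \ref{scaled}, these pairs lie in $\KK(K,\sqrt T/R_k)$ for a fixed $K$. Lemma \ref{compact} provides a limit $(v,\pi)\in\KK(K,\infty)$ which is singular at $(0,0)$.

The time $t_k$ corresponds to $s_k=-(r_k/R_k)^2\to0$, so $u^{(k)}(s_k)\rightharpoonup v(0)$ in $L^2_{loc}$. The integral in \eqref{goodscale} is invariant under the rescaling. By weak lower semicontinuity on each fixed annulus, $v(0)_\tg=0$.

\noindent\textbf{Step 3: the contradiction}\\
Both norms in \eqref{hyp3} are invariant under the rescaling. Fix $t<0$. Along a further subsequence, $p^{(k)}_-(t)$ converges weakly-$*$ in $L^{3/2,\infty}$ to some $h_t\ge0$. By Lemma \ref{compact}(iii), $p^{(k)}(t)=\PP[u^{(k)}(t)]\to\PP[v(t)]$ in distributions. Hence $\PP[v(t)]\ge-h_t$. Proposition \ref{ancient} now gives $v=0$ in $\R^3\times(-1,0)$, which is impossible since $(0,0)$ is singular.
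\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $T$ is a blow-up time, there is a singular point $(x_0,T)$. The norms in the statement are bounded on compact subintervals of $[0,T)$. So if one of the conclusions fails, we are in one of two cases.
\begin{itemize}
\item We have $p\in L^\infty(0,T;L^{3/2,q})$ for some $1\le q<\infty$. Then \eqref{hyp3} holds by Theorem \ref{weakL3}.
\item We have $p_-\in L^\infty(0,T;L^{3/2,q})$ with $q=1$. Then \eqref{hyp3} holds by \eqref{morreyone}.
\end{itemize}
In both cases, H\"older's inequality in Lorentz spaces gives, for $0<r<\frac12$,
$$\int_{B(x_0,1)}\frac{p_-(x,t)}{|x-x_0|+r}dx\le C\|p_-(t)\|_{L^{3/2,q}}\Big\|\frac1{|\cdot|+r}\Big\|_{L^{3,q'}(B(1))}\le C|\log r|^{1-\frac1q}.$$
Taking $r=\sqrt{T-t}$ contradicts \eqref{loglower}.
\end{proof}

\section{Further consequences and remarks}\label{sec.further}

\subsection{Blow-up under a weak-type bound on the pressure}

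Suppose that \eqref{weakp} holds and that $T$ is a blow-up time. By Theorem \ref{weakL3}, $u\in L^\infty_tL^{3,\infty}_x$. Solutions in this class have only finitely many singular points at time $T$, by Choe, Wolf and Yang \cite{CWY} and Seregin \cite{SerW}. This gives the improvement of \cite{BW} stated in the Introduction.

Moreover, \eqref{hyp3} holds by \eqref{Pid}. Theorem \ref{logthm} and H\"older's inequality show that, at each singular point $(x_0,T)$, there is $c>0$ such that
$$\int_{B(x_0,1)}p_-(x,t)^{\frac32}dx\ge c\,|\log(T-t)|\qquad\mbox{for all $t$ close to $T$}.$$
This is a counterpart for the negative pressure of the logarithmic lower bound for $\int|u|^3$ due to Barker and Prange \cite{BP2}. Their constant is explicit, and ours is not.

\subsection{The gradient of the pressure}

Regularity criteria of the form $\nabla p\in L^l_tL^s_x$, with $\frac2l+\frac3s=3$ and $s>1$, were obtained in \cite{BG,Str}. Since $\|p\|_{L^{3/2}}\le C\|\nabla p\|_{L^1}$, Theorem \ref{main} also covers the endpoint $\nabla p\in L^\infty_tL^1_x$.

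\subsection{Questions left open}

We do not know whether the upper limits in Theorem \ref{main} are limits, or whether \eqref{onesided} holds with $L^{3/2}$ in place of $L^{3/2,1}$. By Theorem \ref{logthm}, the latter is true for solutions with bounded Morrey norm. We have not treated points on a no-slip boundary, where the estimate for $\nabla p$ used in Proposition \ref{inter} becomes nonlocal in time.

\section{The endpoint criterion: local setting}\label{sec.local}

\begin{theorem}\label{local}
Let $(u,p)$ be a suitable weak solution in $Q(1)$ with $p\in L^\infty(-1,0;L^{3/2}(B(1)))$. Then $u\in L^\infty(Q(\frac12))$.
\end{theorem}

\begin{proof}
We use the localisation of Neustupa and Penel \cite{NP}, as is done in \cite{BP}. Suppose that the singular set $\Sigma$ meets $\overline{Q(1/2)}$.

\noindent\textbf{Step 1: a regular shell and a first singular time}\\
The set $\Sigma\cap(\overline{B(3/4)}\times[-\frac12,0])$ is compact. By (R3), its images under $(x,t)\mapsto|x|$ and $(x,t)\mapsto t$ are compact null sets. So we can find $\frac12<r_1<r_2<\frac34$ and $t_1\in(-\frac12,-\frac14)$ such that, with $\mathcal S=\{r_1<|x|<r_2\}$, the set $\Sigma$ meets neither $\overline{\mathcal S}\times[t_1,0]$ nor $\overline{B(r_2)}\times\{t_1\}$. Let $T\in(t_1,0]$ be the first time after $t_1$ at which there is a singular point $(x_0,T)$ with $x_0\in\overline{B(r_2)}$. Then $|x_0|<r_1$.

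All spatial derivatives of $u$ are locally bounded off $\Sigma$. The same is true of $p$, because $-\Delta p=\partial_iu_j\partial_ju_i$ and $p\in L^\infty_tL^{3/2}_x$. By the equation, it is also true of $\partial_tu$.

\noindent\textbf{Step 2: localisation}\\
Take $\varphi\in C_0^\infty(B(r_2))$ equal to $1$ near $\overline{B(r_1)}$. The function $u\cdot\nabla\varphi$ has compact support in $\mathcal S$ and zero mean. Let $\mathcal B$ be the Bogovskii operator of $\mathcal S$. It is a linear right inverse of the divergence on functions of zero mean, bounded from $H^k_0(\mathcal S)$ to $H^{k+1}_0(\mathcal S)$ for every $k$, see \cite[Theorem III.3.3]{Gal}. On $\R^3\times[t_1,T)$ we set
$$U=\varphi u-\mathcal B(u\cdot\nabla\varphi),\qquad f=\partial_tU-\Delta U+U\cdot\nabla U+\nabla(\varphi p).$$
The field $U$ is divergence-free, compactly supported, bounded in $L^2$, and equal to $u$ in $B(r_1)$. By Step 1, it is locally Lipschitz from $[t_1,T)$ into every $H^k$, and $f$ is bounded and supported in $\overline{\mathcal S}$.

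Since $\int U\,dx=0$, we have $\int f\,dx=0$. Hence $|\Delta^{-1}\nabla\cdot f|\le C(1+|x|)^{-3}$, and
$$\PP[U]=\varphi p-\Delta^{-1}\nabla\cdot f\in L^\infty(t_1,T;L^{3/2}(\R^3)).$$
The field $U$ solves \eqref{NS} with pressure $\PP[U]$ and force $g=f-\nabla\Delta^{-1}\nabla\cdot f$, which belongs to $L^\infty_t(L^{6/5}\cap L^2)$. By Remark \ref{force}, $U\in L^\infty_tL^{3,\infty}_x$, and its quantities $A$ and $E$ are bounded on cylinders of radius at most $1$.

Choose $d>0$ with $Q((x_0,T),d)\subset B(r_1)\times(t_1,T)$. For $(u,p)$ we have $D\le\|p\|_{L^\infty_tL^{3/2}_x}^{3/2}$ on every cylinder. So there is $K$ such that $(u,p)$ satisfies $A+E+D\le K$ on all subcylinders of $Q((x_0,T),d)$.

\noindent\textbf{Step 3: rescaling and contradiction}\\
We translate $x_0$ to the origin. By H\"older's inequality,
$$\int_{B(1)}\frac{|\PP[U(t)]|}{|y|+\sqrt{T-t}}\,dy\le C|\log(T-t)|^{\frac13}$$
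for $t$ close to $T$. Step 1 of the proof of Theorem \ref{logthm} therefore applies to $U$. It gives times $t_k\uparrow T$ and scales $R_k\to0$, with $\sqrt{T-t_k}/R_k\to0$, for which $U$ satisfies \eqref{goodscale}.

We rescale $(u,p)$ by $R_k$ around $(0,T)$. The rescaled pairs lie in $\KK(K,d/R_k)$, and on $Q(d/R_k)$ the rescalings of $u$ and $U$ coincide. By Lemma \ref{compact}, we obtain $(v,\pi)\in\KK(K,\infty)$ which is singular at $(0,0)$. As before, $v(0)_\tg=0$. The bound for $U$ in $L^{3,\infty}$ passes to $v(t)$, so $\PP[v(t)]\in L^{3/2,\infty}$ for every $t<0$ by \eqref{Pid}. Proposition \ref{ancient} gives $v=0$ in $\R^3\times(-1,0)$, a contradiction.
\end{proof}

\end{document}
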